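\documentclass[10pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\dd}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\allowdisplaybreaks

\begin{document}

\title{A sharp transition between polarisation and consensus\\ in the Holme--Newman model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the co-evolutionary voter model of Holme and Newman on a graph with $n$ vertices and mean degree $L$. A vertex either copies a neighbour or, with probability $\phi=L/(L+2\beta)$, rewires one of its edges to a vertex of its own opinion. We solve the model exactly for degrees ranging from polylogarithmic to dense, and prove that it has a \emph{sharp phase transition} at $\beta=1$. For $\beta<1$, and any number of opinions, the graph splits in time $O(\log n)$ and the opinion densities stay at their initial values. For $\beta>1$, with a number of opinions that is fixed or grows at most like a small power of $L$, one opinion takes over all but $o(n)$ vertices in a time of order $n$. In this phase the densities converge to a Fisher--Wright diffusion, the fraction of discordant edges follows a parabola, and the absorption time has an explicit limit law. All constants are expressed through the survival probability $\rho(\beta)$ of a branching process of paths, which we determine by a continued fraction. The proofs rest on a duality between this branching process and the powers of a \emph{mimicking matrix}.
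\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

When individuals imitate their friends and also choose friends who agree with them, two outcomes compete. Imitation drives the population to \emph{consensus}. The choice of friends drives it to \emph{polarisation}, in which groups with different opinions lose contact. Holme and Newman \cite{HN} introduced a one-parameter model of this competition, and conjectured from simulations that a giant like-minded community appears at a critical value of the parameter. Durrett et al.\ \cite{D12} studied two-opinion variants in which only discordant edges are rewired. For rewiring to the same opinion they arrived at the following picture. The critical value does not depend on the initial densities. On one side of it the graph splits quickly and the densities do not move. On the other side the system diffuses slowly along a curve of quasi-equilibria, called the \emph{arch}, until the minority has essentially disappeared.

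The critical point has been approached through pair approximations \cite{VES}, motif expansions \cite{BG} and other moment closures. These methods disagree with one another, and the usual closures are inaccurate near the transition \cite{DVBG}. On the rigorous side, Basu and Sly \cite{BS} proved, for the variants of \cite{D12} on dense graphs, that splitting is fast when the voting rate is sufficiently small and slow when it is sufficiently large. They left open both the sharpness of the transition and near-consensus under rewiring to the same opinion. Basak, Durrett and Zhang \cite{BDZ} extended part of this work to degrees $n^a$. Eichhorn, Hermann and Seiler \cite{EHS} bounded the probabilities of the two outcomes when discordant edges are deleted.

Scaling limits are known in other regimes. Baldassarri, Braunsteins, den Hollander and Mandjes \cite{BBHM} proved laws of large numbers over bounded time intervals for dense co-evolutionary voter models, by comparison with a mimicking process; see also \cite{BW} for a mean-field limit with path dependence. Among the questions raised in \cite{BBHM} are diffusion limits on time scale $n$, models in which the past of a vertex cannot be summarised by one number, and models with many opinions. Athreya, den Hollander and R\"ollin \cite{AHR} obtained a diffusion limit when opinions change $n$ times faster than edges, so that opinions homogenise over the graph. Avena et al.\ \cite{ABHHQ} obtained one when the rewiring ignores the opinions; a continued fraction appears there as well, for a different reason.

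In the present paper we show that, at large degree, the Holme--Newman model is \emph{exactly solvable}. Opinions and edges evolve on the same time scale, and the feedback is not assumed to be weak. We locate the critical point and establish the whole picture described above, at every non-critical value of the parameter. To our knowledge, this is the first proof of a sharp transition between polarisation and consensus in a co-evolutionary voter model.

\subsection{The model and the general strategy}
\label{sec:strategy}

The state is a multigraph on $[n]$ with $nL/2$ edges, together with opinions $x_i\in[m]$, $i\in[n]$. The set $V_a$ of vertices with opinion $a$ is called a \emph{community}. Fix $\beta>0$. Every non-isolated vertex $i$ performs the following moves.
\begin{itemize}
\item \emph{Vertex dynamics.} At rate $\beta$ it selects one of its edge-ends uniformly at random, and adopts the opinion at the other end of that edge.
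\item \emph{Edge dynamics.} At rate $L/2$ it selects one of its edge-ends uniformly at random, and moves the other end of that edge to a uniformly chosen vertex of its own community (possibly $i$).
\end{itemize}
This is the model of \cite{HN} in continuous time, with rewiring probability $\phi=L/(L+2\beta)$. As in \cite{HN}, loops and multiple edges are allowed, and the rewired edge need not be discordant. Each edge is refreshed at rate about $1$, and reappears inside a community. The model is therefore a relative of the strongly polarising limit $q=\infty$ of the nonlinear model in \cite[Section 3.5]{BBHM}.

\medskip\noindent
\underline{\emph{Step 1: Replace the graph by a mimicking matrix.}} Let $\Pi(t)_{ij}=\one\{x_i(t)=x_j(t)\}/|V_{x_i(t)}(t)|$. This is the orthogonal projection onto the vectors that are constant on communities. Let $J$ be the matrix with all entries $1/n$, and define
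\begin{equation}\label{eq:K}
K(t)=\ee^{-t}J+\int_0^t\dd s\,\ee^{-(t-s)}\,\Pi(s),\qquad\text{so that}\qquad K'=\Pi-K .
\end{equation}
We show that the adjacency matrix divided by $L$ is close to $K$ in operator norm. The idea of comparing with a simpler mimicking object is taken from \cite{BBHM}. Our $K$ is driven by the true opinions, which is why the comparison can last for a long time.

\medskip\noindent
\underline{\emph{Step 2: Close the equations.}} Suppose that $m=2$. Let $f$ be the centred and normalised indicator of $V_1$, and put $\mu_k=\ip{f}{K^kf}$. Then $\Pi=J+ff^\top$, and $f$ has drift close to $\beta(K-I)f$. This leads to
\begin{equation}\label{eq:hier}
\mu_k'=\sum_{j+l=k-1}\mu_j\mu_l-k\mu_k+2\beta(\mu_{k+1}-\mu_k),\quad k\ge1,\qquad \mu_0=1 .
\end{equation}
The opinion densities do not appear in \eqref{eq:hier}. For $m>2$ the same equations hold with matrices in place of numbers.

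\medskip\noindent
\underline{\emph{Step 3: Solve the equations by duality.}} The system \eqref{eq:hier} is the backward equation of a branching process. This process survives if and only if $\beta>1$.

\medskip\noindent
\underline{\emph{Step 4: Extension to long times.}} For $\beta<1$ we exhibit a Lyapunov function for the finite system. For $\beta>1$ the duality shows that a spectral gap regenerates itself. The gap keeps the degrees regular, and this in turn keeps Step 1 valid. We run this loop with a family of stopping times, a device also used in \cite{BS}.

\subsection{Key definitions}

Let $A_{ij}$ be the number of edges between $i$ and $j$, with loops counted twice, and let $d_i=\sum_jA_{ij}$. Put
\[
W=A/L,\qquad \delta_i=d_i/L,\qquad P_{ij}=A_{ij}/d_i,\qquad \Gamma={\rm diag}(\delta)-W ,
\]
with $P_{ii}=1$ if $i$ is isolated. Let $\one_a$ be the indicator of $V_a$, and put $N_a=|V_a|$ and $p_a=N_a/n$. For $S\subseteq[m]$, define $\one_S$, $N_S$, $p_S$ by summing over $a\in S$. Put
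\[
D_S=\ip{\one_S}{\Gamma\one_S},\qquad D=\sum_aD_a,\qquad \tau=\inf\{t\ge 0\colon D(t)=0\}.
\]
Thus $LD_S$ is the number of edges leaving $\bigcup_{a\in S}V_a$, and $D/n$ is the fraction of discordant edges. No opinion changes after the \emph{absorption time} $\tau$. We write $\|\cdot\|$ for the Euclidean norm and the operator norm, and $\preceq$ for the order on symmetric matrices.

\medskip\noindent
{\bf Assumption 1.} $\log^4n\le L\le n$, and the initial state is deterministic and satisfies
\begin{equation}\label{eq:init}
\|W(0)-J\|+\max_i|\delta_i(0)-1|\to0 .
\end{equation}

This assumption is in force throughout. By the matrix Bernstein inequality, \eqref{eq:init} holds in probability for the Erd\H{o}s--R\'enyi graph and for edges placed independently and uniformly. The initial opinions may depend on the graph.

Fix a sequence $\eps=\eps_n\to0$ that is at least $(\log n)^{-1/4}$ and at least twice the left-hand side of \eqref{eq:init}. Put $\ell=\log^2n$. We always take $n$ large, and whp means with probability tending to $1$. Constants $C,c$ and those in $O(\cdot)$ depend only on $\beta$ and on parameters that have been declared fixed. The \emph{drift} of a process is the time derivative of its compensator.

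\subsection{Outline}

Our results cover three regimes.
\begin{itemize}
\item For every $\beta$, Section~\ref{sec:bounded} identifies the limit of the number of discordant edges over bounded times. It vanishes as $t\to\infty$ if and only if $\beta\le1$.
\item For $\beta<1$, Section~\ref{sec:sub} proves polarisation in logarithmic time.
\item For $\beta>1$, Section~\ref{sec:super} proves the arch, the diffusion limit and consensus.
\end{itemize}
Together they give the following. Suppose that every initial community has at least $n^{9/10}$ vertices and that $L\ge m^2\log^{10}n$. Then whp
\begin{equation}\label{eq:summary}
\max_ap_a(\tau)=\begin{cases}\max_ap_a(0)+o(1),&\beta<1,\\ 1-o(1),&\beta>1.\end{cases}
\end{equation}
In the notation of \cite{HN}, the critical rewiring probability satisfies $1-\phi_c\sim2/L$. When $m\to\infty$ and the initial communities have equal sizes, \eqref{eq:summary} says that a giant community is born at $\beta=1$.

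Section~\ref{sec:concl} lists what remains open. Appendix~\ref{appA} states the concentration inequality that we use, and Appendix~\ref{appB} contains the proofs of two technical lemmas.

\section{Bounded times: the exact solution}
\label{sec:bounded}

\subsection{Preparations}

The \emph{path process} $(\xi_t)_{t\ge0}$ is a Markov chain on finite ordered lists of paths. Each path gains an edge at its right end at rate $2\beta$. Each edge is deleted at rate $1$. Deleting the $(j+1)$-st edge of a path of length $k$ replaces that path by two paths, of lengths $j$ and $k-1-j$. Paths of length $0$ are discarded. Let $Z_t$ be the number of paths and $|\xi_t|$ the number of edges. The chain does not explode, because $|\xi_t|$ is dominated by a Yule process. Start from a single edge, and put
\[
\rho_t=\PP(Z_t\ge1),\qquad \rho=\rho(\beta)=\lim_{t\to\infty}\rho_t .
\]

\subsection{Main results: Theorems \ref{thm:lln}--\ref{thm:rho}}

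Our first theorem is a law of large numbers for the number of edges between any two groups of opinions.

\begin{theorem}\label{thm:lln}
Let $\beta>0$ and $\min_aN_a(0)\ge\log^2n$. For every fixed $T$, in probability,
\[
\sup_{t\le T}\ \max_{\emptyset\ne S\subseteq[m]}\left|\frac{D_S(t)}{N_S(t)}-\rho_t\,(1-p_S(t))\right|\to0 .
\]
\end{theorem}

Our second theorem identifies the order parameter.

\begin{theorem}\label{thm:rho}
$\rho(\beta)>0$ if and only if $\beta>1$. In that case $\rho$ is the unique positive solution of
\begin{equation}\label{eq:cf}
2(\beta-1)=\cfrac{3\cdot4\beta^2\rho}{2(3+2\beta)+\cfrac{4\cdot4\beta^2\rho}{3(4+2\beta)+\cfrac{5\cdot4\beta^2\rho}{4(5+2\beta)+\cdots}}}\ .
\end{equation}
Moreover, $\rho(\beta)\sim\frac53(\beta-1)$ as $\beta\downarrow1$.
\end{theorem}

\subsection{Numerical examples}

Equation \eqref{eq:cf} gives $\rho\approx0.474,\ 0.652,\ 0.795$ for $\beta=1.5,\ 2,\ 3$. For comparison, the pair approximation inserts $\mu_2=\mu_1^2$ into the first equation of \eqref{eq:hier}. It predicts $\rho=1-1/(2\beta)$, that is, $0.667,\ 0.75,\ 0.833$. Its critical point is $\beta=\frac12$, in line with the value $1-\phi_c\sim1/L$ found in \cite{VES} for a related model. The pair approximation thus misses the critical point by a factor $2$, even in the limit of infinite degree.

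\subsection{Proof of the main theorems}

The matrix $K$ is symmetric and doubly stochastic, and satisfies $J\preceq K\preceq I$ and ${\rm tr}\,K\le m$.

In Section~\ref{sec:super} we will discard small communities that have broken away. We therefore work with an adapted, right-continuous, decreasing family of sets $R(t)\subseteq[n]$. We require that $R(t)^c$ is a union of communities that have had no outgoing edge since time $t-\log n\ge0$. Such communities never change again. Outside Section~\ref{sec:super} we take $R(t)=[n]$. Write $I_B$ for the coordinate projection onto $B\subseteq[n]$. Since $\Pi(s)$ commutes with $I_{R(t)}$ for $s\in[t-\log n,t]$, \eqref{eq:K} gives
\begin{equation}\label{eq:off}
\|I_{R(t)^c}K(t)I_{R(t)}\|\le1/n .
\end{equation}
With a constant $C_0$ to be chosen in Lemma~\ref{lem:mimic}, define
\begin{align*}
\sigma_1&=n^2\wedge\inf\{t\colon|\delta_i(t)-1|>\eps\text{ for some }i\in R(t)\},\\
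\sigma_2&=\inf\{t\colon\|(W(t)-K(t))I_{R(t)}\|>C_0\eps\}.
\end{align*}
For $t<\sigma_1\wedge\sigma_2$ we have
\begin{equation}\label{eq:approx}
\|(P-K)I_R\|+\|(\Gamma-(I-K))I_R\|=O(\eps).
\end{equation}

\subsubsection{A conserved quantity}

Community sizes are not martingales, but the following combinations of size and volume are:
\[
Y_a=\frac1{1+2\beta}\sum_{i\in V_a}(1+2\beta\delta_i),\qquad \sum_aY_a=n .
\]

\begin{lemma}\label{lem:mart}
Each $Y_a$ is a martingale. Up to time $\sigma_1$ we have $Y_a=(1+O(\eps))N_a$, the jumps of $Y_a$ are at most $2$, every change of $V_a$ changes $Y_a$ by at least $\frac12$, and
\begin{equation}\label{eq:cov}
\frac{\dd}{\dd t}\langle Y_a,Y_b\rangle_t=(2\beta+O(\eps))\ip{\one_a}{\Gamma\one_b}.
\end{equation}
\end{lemma}

\begin{proof}
Only moves along discordant edges change the $Y$'s. An edge $ij$ with $x_i=a\ne b=x_j$ carries two votes and two rewirings, each of which transfers mass between $Y_a$ and $Y_b$. Multiplying their rates by the increments of $(1+2\beta)Y_a$ gives
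\[
-\frac\beta{d_i}(1+2\beta\delta_i)+\frac\beta{d_j}(1+2\beta\delta_j)+\frac L{2d_i}\,\frac{2\beta}L-\frac L{2d_j}\,\frac{2\beta}L=0 .
\]
Before $\sigma_1$, the two votes have total rate $(2\beta+O(\eps))/L$ and change $Y_a$ by $\pm(1+O(\eps))$. The two rewirings have total rate $O(1)$ and change $Y_a$ by at most $1/L$. Summing over edges gives \eqref{eq:cov}. The remaining claims are immediate.
\end{proof}

Summing \eqref{eq:cov} over $a\in S$, $b\notin S$, we see that $Y_S=\sum_{a\in S}Y_a$ has variance rate $(2\beta+O(\eps))D_S$. Also $D_a\le2N_a$ before $\sigma_1$. So \eqref{eq:freed} gives the following. If $\theta$ is a stopping time, $y=Y_a(\theta)$, $0<\alpha\le\frac12$ and $s\ge1$, then
\begin{equation}\label{eq:slow}
\PP\big(|Y_a(t)-y|\ge\alpha y\text{ for some }t\in[\theta,(\theta+s)\wedge\sigma_1]\ \big|\ \mathcal F_\theta\big)\le2\ee^{-c\alpha^2y/s}.
\end{equation}

\subsubsection{The mimicking matrix}

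\begin{lemma}\label{lem:mimic}
If $C_0$ is large enough, then $\sigma_2>\sigma_1$ whp.
\end{lemma}

\begin{proof}
At rate $\frac L2P_{ij}\Pi_{ik}$ an edge $ij$ is replaced by $ik$, and $W$ jumps by
$L^{-1}[e_i(e_k-e_j)^\top+(e_k-e_j)e_i^\top]$. The drift of $W$ is therefore $\Pi-\frac12(P+P^\top)$. Let $\mathcal M$ be the compensated sum of the jumps with $i\in R(t-)$, stopped at $\sigma_1$. The other jumps do not affect $R(t)\times R(t)$. On that block, for $t\le\sigma_1$,
\[
W(t)-K(t)=\ee^{-t}(W(0)-J)+\int_0^t\dd s\,\ee^{-(t-s)}\big(W-\tfrac12(P+P^\top)\big)(s)+\int_0^t\ee^{-(t-s)}\dd\mathcal M(s).
\]
The first two terms are $O(\eps)$, because $P={\rm diag}(\delta)^{-1}W$ and $\|W\|\le1+\eps$ on $R(s)\times R(s)$.

A jump of $\mathcal M$ has norm at most $3/L$, and its square is $\preceq9L^{-2}I_{\{i,j,k\}}$. A given vertex plays the role of $i$, $j$ or $k$ at total rate at most $2L$. So the quadratic variation per unit time is $\preceq(18/L)I$. By \eqref{eq:freed}, the oscillation of $\mathcal M$ over a unit interval exceeds $\eps$ with probability at most $2n\ee^{-c\eps^2L}=o(n^{-2})$. Take a union bound over $n^2$ intervals, and integrate by parts on each of them. This shows that whp the third term is $O(\eps)$ for all $t\le\sigma_1$. On the block $R(t)^c\times R(t)$ the matrix $W$ vanishes, and \eqref{eq:off} applies.
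\end{proof}

Fix $\gamma>0$. Call a time \emph{$\gamma$-mixing} if $|\sum_{i\in R}(\delta_i-1)|\le\eps|R|/4$, and $\ip f{\Gamma f}\ge\gamma\|f\|^2$ for all $f\perp\one$ supported in $R$. Let $\kappa(t)$ be the Lebesgue measure of the set of times in $[0,t]$ that are not $\gamma$-mixing. The next lemma is proved in Appendix~\ref{appB}.

\begin{lemma}\label{lem:deg}
$\PP\big(\sigma_1<n^2,\ \kappa(\sigma_1)\le2L/\log^2n\big)\to0$.
\end{lemma}

Since $\kappa(t)\le t$, Lemmas~\ref{lem:mimic}--\ref{lem:deg} imply that
\begin{equation}\label{eq:short}
\sigma_1\wedge\sigma_2>\log^2n\quad\text{whp}.
\end{equation}

\subsubsection{Duality}

For a sequence $M=(M_k)_{k\ge1}$ of square matrices, put $M_0=I$ and
\[
G_k(M)=\sum_{j+l=k-1}M_jM_l-kM_k+2\beta(M_{k+1}-M_k).
\]

\begin{lemma}\label{lem:dual}
For all $T,\zeta>0$ there are $r\in\mathbb N$ and $\zeta'>0$ such that the following holds in every dimension. Let $t\le T$ and $b\in[0,1]$. Suppose that, for all $1\le k\le r+1$ and $s\le t$,
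\[
\|M_k(s)\|\le1+\zeta',\qquad\Big\|M_k(s)-M_k(0)-\int_0^s\dd s'\,G_k(M(s'))\Big\|\le\zeta'.
\]
Suppose also that $M_k(0)=uu^\top+C_k$, where $C_k$ is symmetric, $\|C_k\|\le b$, $\|C_ku\|\le\zeta'$ and $|\|u\|^2-1|\le\zeta'$. Then
\[
\|M_1(t)-(1-\rho_t)I-\rho_tuu^\top\|\le\E[b^{Z_t};Z_t\ge1]+\zeta .
\]
\end{lemma}

\begin{proof}
Let $\vartheta$ be the first time that $|\xi|=r$, and fix $r$ so that $\PP(\vartheta\le T)\le\zeta/20$. Put $\widehat M_k(s)=M_k(0)+\int_0^sG_k(M)$. Then $\widehat M_k'=G_k(\widehat M)+O(\zeta')$ for $k<r$, almost everywhere.

For a list $\xi=(k_1,\dots,k_z)$ with $|\xi|\le r$, let $F(s,\xi)=\widehat M_{k_1}(s)\cdots\widehat M_{k_z}(s)$, the empty product being $I$. For small $\zeta'$ we have $\|F\|\le2$. Let $\mathcal L$ be the generator of the path process. The product rule gives $\partial_sF=\mathcal LF+O(\zeta')$ when $|\xi|<r$. By Dynkin's formula,
\[
M_1(t)=\E\,F(t-t\wedge\vartheta,\xi_{t\wedge\vartheta})+O(\zeta').
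\]
On $\{\vartheta>t\}$ the integrand equals $I$ if $Z_t=0$. If $\xi_t=(k_1,\dots,k_z)$ with $z\ge1$, then it equals $uu^\top+C_{k_1}\cdots C_{k_z}+O(\zeta')$, and $\|C_{k_1}\cdots C_{k_z}\|\le b^z$. The event $\{\vartheta\le t\}$ contributes an error of at most $\zeta/5$. Now take $\zeta'$ small.
\end{proof}

We next show that the finite system satisfies the hypotheses of Lemma~\ref{lem:dual} in a time window. Let $t_0\le n^2$ be deterministic, let $\cA$ be an $\mathcal F_{t_0}$-measurable set of opinions, and let $\sigma\le\sigma_1\wedge\sigma_2$ be a stopping time. Put $\cS(t)={\rm span}\{\one_a(t)\colon a\in\cA\}$, and let $B(t)$ be the set of vertices with an opinion outside $\cA$.

\begin{proposition}\label{prop:window}
Fix $T,\zeta>0$ and $b\in[0,1]$. Suppose that, for all $t_0\le t<\sigma\wedge(t_0+T)$:
\begin{itemize}
\item[(a)] for $a\in\cA$, $V_a(t)\subseteq R(t)$, $N_a(t_0)\ge\ell/2$ and $N_a(t)=(1+O(\eps))N_a(t_0)$;
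\item[(b)] $|B(t)|\le\eps n$, and $\|I_{B(t)}K(t)^jf\|\le j\eps\|f\|$ for all $f\in\cS(t)$ and $j\ge1$;
\item[(c)] either $m\le\eps\min_{a\in\cA}N_a(t_0)$, or $K_{ii}(t)\le\eps$ for all $i\in R(t)$;
\item[(d)] $\ip f{(K(t_0)-J)f}\le b\|f\|^2$ for all $f\in\cS(t_0)$.
\end{itemize}
Then, outside an event of probability $O(n^{-3})$, the following holds on $\{t_0<\sigma\}$. For all $t\in[t_0,\sigma\wedge(t_0+T)]$ and $f\in\cS(t)$,
\[
\big|\ip f{(I-K(t))f}-\rho_{t-t_0}\ip f{(I-J)f}\big|\le\big(\E[b^{Z_{t-t_0}};Z_{t-t_0}\ge1]+\zeta\big)\|f\|^2 .
\]
\end{proposition}

\begin{proof}
Let $U(t)$ be the matrix with columns $\one_a(t)/\sqrt{N_a(t_0)}$, $a\in\cA$. For $k\ge1$ put $M_k=U^\top K^kU$. By (a), $U^\top U=I+O(\eps)$. This remains true at time $\sigma$, since one vote changes $N_a$ by at most $1$. In particular, $\|M_k\|\le1+O(\eps)$. Fix $k$.

\medskip\noindent
\emph{Step I: the motion of $K$.} We have $(K^k)'=\sum_{j+l=k-1}K^j\Pi K^l-kK^k$. Moreover, $\Pi=U(U^\top U)^{-1}U^\top+\widetilde\Pi$ with $0\preceq\widetilde\Pi\preceq I_B$. By (b), the motion of $K$ contributes $\sum_{j+l=k-1}M_jM_l-kM_k+O(\eps)$ to the drift of $M_k$.

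\medskip\noindent
\emph{Step II: the votes.} When vertex $i$ switches from $a$ to $a'$, the matrix $U$ jumps by $e_iz^\top$. Here $z=e_{a'}/\sqrt{N_{a'}(t_0)}-e_a/\sqrt{N_a(t_0)}$, where terms with an opinion outside $\cA$ are omitted. With $g_i=U^\top K^ke_i$, the jump of $M_k$ is
\begin{equation}\label{eq:jump}
zg_i^\top+g_iz^\top+(K^k)_{ii}\,zz^\top .
\end{equation}
The drift of $U$ is $\beta(P-I)U$, which equals $\beta(K-I)U+O(\eps)$ by \eqref{eq:approx}. So the first two terms in \eqref{eq:jump} contribute $2\beta(M_{k+1}-M_k)+O(\eps)$ to the drift of $M_k$.

Votes that change $V_a$ occur at rate $O(N_a)$. Hence, summing over all possible votes,
\begin{equation}\label{eq:zz}
\textstyle\sum{\rm rate}\cdot zz^\top\preceq CI .
\end{equation}
We have $(K^k)_{ii}\le K_{ii}$. Under the second alternative in (c), the last term in \eqref{eq:jump} therefore contributes $O(\eps)$. Under the first alternative it contributes at most $2\beta\,{\rm tr}K/\min_aN_a(t_0)=O(\eps)$. Altogether, the drift of $M_k$ is $G_k(M)+O(\eps)$.

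\medskip\noindent
\emph{Step III: the fluctuations.} We have $\|z\|^2\le4/\ell$. Since $K^k$ is stochastic, we also have $\|g_i\|^2\le2/\ell$. So \eqref{eq:jump} has norm $O(1/\ell)$, and its square is $\preceq(C/\ell)(zz^\top+g_ig_i^\top)$. Each vertex votes at rate $\beta$, and $\sum_ig_ig_i^\top=M_{2k}\preceq2I$. With \eqref{eq:zz}, the quadratic variation of $M_k$ over the window is $\preceq(C/\ell)I$. By \eqref{eq:freed}, for fixed $\zeta'>0$ the martingale part of $M_k$ exceeds $\zeta'/2$ in norm with probability at most $2n\ee^{-c\ell}=O(n^{-3})$.

\medskip\noindent
\emph{Step IV: the initial condition.} At time $t_0$ the matrix $U$ is an isometry. Put $u=U^\top\one/\sqrt n$ and $C_k=U^\top(K^k-J)U$, so that $M_k=uu^\top+C_k$. Since $K^k-J=(K-J)^k$, (d) gives $0\preceq C_k\preceq C_1\preceq bI$. Also $Uu=\one_{B^c}/\sqrt n$ and $(K^k-J)\one=0$. Hence $\|C_ku\|\le\sqrt\eps$ and $\|u\|^2=1-O(\eps)$.

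Lemma~\ref{lem:dual} now applies, with $\zeta/2$ in place of $\zeta$. For $f=U(t)y$ we have $\ip f{Kf}=\ip y{M_1y}$, $\|f\|^2=(1+O(\eps))\|y\|^2$ and $\ip f{Jf}=\ip uy^2+O(\eps)\|y\|^2$. The claim follows.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:lln}}

Let $\sigma$ be the minimum of $\sigma_1$, $\sigma_2$ and the first time that $|Y_a(t)/Y_a(0)-1|>\eps$ for some $a$. By \eqref{eq:slow} and \eqref{eq:short}, $\sigma>T$ whp. Apply Proposition~\ref{prop:window} with $t_0=0$, $\cA=[m]$ and $b=0$. Condition (a) holds by the choice of $\sigma$. Condition (b) holds because $B=\emptyset$, (c) because $K_{ii}\le1/n+2/\ell$, and (d) because $K(0)=J$. Take $f=\one_S$ and use \eqref{eq:approx}. \qed

\subsubsection{Proof of Theorem \ref{thm:rho}}

\emph{The threshold.} The drift of $|\xi|$ is $2\beta Z-|\xi|$, and the drift of $Z$ is $|\xi|-2Z$. Finitely many states have $|\xi|\le r$, and extinction is possible from each of them. So almost surely the process either dies out or satisfies $|\xi_t|\to\infty$.

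If $\beta\le1$, then $|\xi|+Z$ has drift $2(\beta-1)Z\le0$. It is a non-negative supermartingale, so it cannot tend to infinity, and $\rho=0$. If $\beta>1$, then choose $\alpha\in(1,\beta)$. The process $V=|\xi|+\alpha Z$ has drift at least $(\alpha-1)|\xi|$, bounded jumps, and total jump rate at most $(1+2\beta)|\xi|$. Hence $\ee^{-\lambda V}$ is a supermartingale for small $\lambda>0$, and $1-\rho\le\ee^{-\lambda(1+\alpha)}<1$.

\medskip\noindent
\emph{The continued fraction.} Let $\beta>1$. Let $q_k$ be the extinction probability starting from one path of length $k$, so that $q_0=1$ and $q_1=1-\rho$. Conditioning on the first jump gives
\[
(k+2\beta)q_k=\sum_{j+l=k-1}q_jq_l+2\beta q_{k+1},\qquad k\ge1 .
\]
For $Q(z)=\sum_{k\ge0}q_kz^k$, $|z|<1$, this reads
\[
zQ'+2\beta(Q-1)=zQ^2+2\beta(Q-1-q_1z)/z .
\]
The function $g(z)=\exp(-\int_0^zQ)$ is analytic in the unit disc, and solves the linear equation
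\[
z^2g''+2\beta(z-1)g'+2\beta(\rho z-1)g=0 .
\]
Write $g(z)=\sum_k(-1)^kc_kz^k$ and $b_k=(k-1)(k+2\beta)$. Then $c_0=c_1=1$ and
\begin{equation}\label{eq:rec}
2\beta(k+1)c_{k+1}+b_kc_k=2\beta\rho\,c_{k-1},\qquad k\ge1 .
\end{equation}
In particular, $c_2=\rho/2$ and $c_3=(\beta-1)\rho/(6\beta)$.

For $y>0$ and $k\ge3$, let $t_k(y)$ be the continued fraction generated by $t_k=4\beta^2ky/(b_k+t_{k+1})$. It converges, because the $k$-th map has Lipschitz constant $O(k^{-3})$ on $[0,\infty)$. Also $t_k=O(1/k)$. The right-hand side of \eqref{eq:cf} is $t_3(\rho)$.

We now use Pincherle's classical argument. Put $\tilde c_2=1$ and $\tilde c_k=\tilde c_{k-1}t_k(\rho)/(2\beta k)$. This sequence satisfies \eqref{eq:rec} for $k\ge3$, and $\tilde c_k\le C^k/(k!)^2$. Since $|c_k|\le C^k$, the quantity $w_k=c_k\tilde c_{k+1}-c_{k+1}\tilde c_k$ satisfies $|w_k|\le C^k/(k!)^2$. On the other hand, \eqref{eq:rec} gives $w_k=-\rho w_{k-1}/(k+1)$ for $k\ge3$. These two facts force $w_2=0$. Hence $t_3(\rho)=6\beta c_3/c_2=2(\beta-1)$, which is \eqref{eq:cf}.

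Backward induction on the truncated fractions shows that $t_k(y)$ is non-decreasing and $t_k(y)/y$ is non-increasing. So $t_3(y)=12\beta^2/(b_3/y+t_4(y)/y)$ is strictly increasing, which gives uniqueness. As $\beta\downarrow1$, $t_4(\rho)$ stays bounded, so $\rho\to0$. Then $t_3(\rho)\sim12\rho/10$, and the asymptotics follows. \qed

\section{Slow voting: polarisation}
\label{sec:sub}

\subsection{Preparations}

Theorems~\ref{thm:lln}--\ref{thm:rho} show that for $\beta\le1$ the discordant edges become rare. To prove that they disappear, we need errors that are small relative to $D$. We obtain them from the function
\[
\Phi=\sum_a\big[(1+\beta)D_a-\beta\|\Gamma\one_a\|^2\big].
\]

\subsection{Main result: Theorem \ref{thm:sub}}

\begin{theorem}\label{thm:sub}
Let $\beta<1$. The number of opinions and their initial placement are arbitrary.
\begin{itemize}
\item[(i)] $\tau\le12(1-\beta)^{-1}\log n$ whp.
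\item[(ii)] $\sup_{t\ge0}\max_a|p_a(t)-p_a(0)|\to0$ in probability.
\item[(iii)] $\sum_aN_a(\tau)^2\le4\sum_aN_a(0)^2+O_{\PP}(n)$.
\end{itemize}
\end{theorem}

In \cite{HN}, $m$ is proportional to $n$ and the initial opinions are independent and uniform. In that setting, (iii) says that the final community of a typical vertex has bounded size.

\subsection{Proof of the main theorem}

Put $t_n=12(1-\beta)^{-1}\log n$ and $\sigma=\sigma_1\wedge\sigma_2\wedge t_n$. By \eqref{eq:short}, $\sigma=t_n$ whp. Since $K\succeq0$, \eqref{eq:approx} gives
\[
0\preceq\Gamma\preceq(1+O(\eps))I .
\]
This holds at time $\sigma$ as well, because the jumps of $\Gamma$ are $O(1/L)$.

Fix $a$, and write $v=\Gamma\one_a$ and $Q_a=\|v\|^2$. Then $Q_a\le(1+O(\eps))D_a$, and hence $D/2\le\Phi\le2D$. Call an edge \emph{crossing} if it has exactly one end in $V_a$. The number of crossing edges at $i$ is $L|v_i|$, so $\sum_i|v_i|=2D_a$. Moreover, $v_i=s_i|v_i|$, where $s_i=1$ on $V_a$ and $s_i=-1$ elsewhere.

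\medskip\noindent
\emph{Votes.} The $i$-th entry of $\one_a$ flips at rate $\beta|v_i|/\delta_i$. This changes $D_a$ by $-2|v_i|+\Gamma_{ii}$, and changes $Q_a$ by $-2s_i(\Gamma v)_i+(\Gamma^2)_{ii}$. So the votes contribute
\[
\beta\sum_i\frac1{\delta_i}\Big[-2(1+\beta)v_i^2+2\beta v_i(\Gamma v)_i+|v_i|\big((1+\beta)\Gamma_{ii}-\beta(\Gamma^2)_{ii}\big)\Big]
\]
to the drift of $(1+\beta)D_a-\beta Q_a$. We have $(\Gamma^2)_{ii}\ge\Gamma_{ii}^2$ and $\Gamma_{ii}\in[0,1+\eps]$. On this interval, $(1+\beta)y-\beta y^2\le1+\eps$. Also $\sum_iv_i(\Gamma v)_i/\delta_i\le(1+O(\eps))Q_a$. The contribution is therefore at most
\[
2\beta D_a-2\beta Q_a+O(\eps)D_a .
\]

\noindent
\emph{Rewirings.} A rewiring never creates a crossing edge. A crossing edge $ij$ is removed at rate $1+O(\eps)$. Its removal lowers $D_a$ by $1/L$, and lowers $Q_a$ by at most $2(|v_i|+|v_j|)/L$. The sum of $(|v_i|+|v_j|)/L$ over the crossing edges equals $Q_a$. So the rewirings contribute at most
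\[
-(1+\beta)D_a+2\beta Q_a+O(\eps)D_a .
\]

The terms with $Q_a$ cancel. Before $\sigma$, the drift of $\Phi$ is thus at most
\[
-(1-\beta-O(\eps))D\le-\tfrac12(1-\beta)D\le-\tfrac14(1-\beta)\Phi .
\]
We have $\Phi(0)\le2n$, and $\Phi\ge1/(2L)$ whenever $D>0$. Hence
\[
\PP(\tau>t_n,\ \sigma=t_n)\le4nL\,\ee^{-(1-\beta)t_n/4}\le4/n ,
\]
which proves (i). The drift bound also gives $\E\int_0^\sigma\dd t\,D(t)=O(n)$. By \eqref{eq:cov} and Doob's inequality,
\[
\E\sum_a\sup_{t\le\sigma}(Y_a(t)-Y_a(0))^2=O(n).
\]
Since $Y_a=(1+O(\eps))N_a$ up to $\sigma$, and $\tau\le\sigma$ whp, (ii) and (iii) follow. \qed

\section{Fast voting: diffusion and consensus}
\label{sec:super}

\subsection{Preparations}

Throughout this section $\beta>1$, and we make the following additional assumption.

\medskip\noindent
{\bf Assumption 2.} $\min_aN_a(0)\ge n^{9/10}$ and $L\ge m^2\log^{10}n$.

\medskip
In particular, $m\le n^{1/10}$. The assumption covers any fixed number of opinions with positive densities, and on dense graphs it allows $n^{1/10}$ opinions.

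Let $\cK_t$ be the number of blocks of Kingman's coalescent \cite{Ki} in which each pair of blocks merges at rate $2\beta\rho$. Thus $\cK$ starts at infinity, is finite for $t>0$, and jumps from $k$ to $k-1$ at rate $\beta\rho k(k-1)$.

\subsection{Main results: Theorems \ref{thm:arch}--\ref{thm:cons}}

The first theorem shows that the arch is a parabola, and that the system stays on it at all times after an initial transient.

\begin{theorem}\label{thm:arch}
In probability,
\[
\sup_{t\ge0}\Big|\frac{D(t)}n-\rho_t\Big(1-\sum_ap_a(t)^2\Big)\Big|\to0 .
\]
\end{theorem}

The second theorem describes the motion along the arch.

\begin{theorem}\label{thm:fw}
Fix $r$. Let $S_1,\dots,S_r$ be a partition of $[m]$ such that the initial densities $p_{S_i}(0)$ converge. Then $(p_{S_1}(nt),\dots,p_{S_r}(nt))_{t\ge0}$ converges in distribution, in the Skorokhod topology, to the Fisher--Wright diffusion with generator
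\[
\beta\rho\sum_{i,j=1}^ry_i(\one\{i=j\}-y_j)\,\partial_i\partial_j .
\]
For two opinions the limit solves $\dd y=\sqrt{2\beta\rho\,y(1-y)}\,\dd B$, with $B$ a standard Brownian motion.
\end{theorem}

The third theorem describes the final state and the time needed to reach it.

\begin{theorem}\label{thm:cons}
Whp, $\max_aN_a(\tau)\ge n-m\log^4n$. For every $t>0$,
\[
\PP(\tau\le nt)-\E\sum_ap_a(0)^{\cK_t}\to0 .
\]
In particular, if $\max_ap_a(0)\to0$, then $\tau/n$ converges in distribution to a sum of independent exponential variables with rates $\beta\rho k(k-1)$, $k\ge2$. This sum has mean $1/(\beta\rho)$.
\end{theorem}

\subsection{Proof of the main theorems}

\subsubsection{Regeneration of the spectral gap}

We first record that, for every $b\in[0,1)$,
\begin{equation}\label{eq:many}
\E[b^{Z_t};Z_t\ge1]\to0,\qquad t\to\infty .
\end{equation}
Indeed, the proof of Theorem~\ref{thm:rho} shows that $\PP(1\le|\xi_t|\le r)\to0$ for every $r$. In each path of $\xi_t$, let the first edge form a group, and put the remaining edges into consecutive pairs, with at most one left over. This gives at least $|\xi_t|/2$ groups. Call a group successful if its last edge survives until time $t+1$ and, in the case of a pair, its first edge does not. Groups succeed independently, each with probability at least $\ee^{-1}(1-\ee^{-1})$. The surviving edges of successful groups lie in different paths of $\xi_{t+1}$. This proves \eqref{eq:many}.

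Proposition~\ref{prop:window} gives no control over very small communities, so we follow these separately. Put
\[
\theta_a=\inf\{t\colon Y_a(t)\le\ell\},\qquad\theta_a'=\log n+\inf\{t\ge\theta_a\colon D_a(t)=0\}.
\]
Opinion $a$ is \emph{live} before $\theta_a$, \emph{dying} during $[\theta_a,\theta_a')$, and \emph{retired} from $\theta_a'$ on. Let $R(t)$ be the set of vertices whose opinion is not retired. Put
\[
T_*=m^2\log^8n,\qquad s_*=m^2\log^{10}n .
\]
Fix a small $\eta\in(0,\rho/2]$. By \eqref{eq:many}, we can fix an integer $T\ge1$ such that
\begin{equation}\label{eq:T}
\E[(1-\rho/2)^{Z_t};Z_t\ge1]+\rho_t-\rho\le\eta/2,\qquad t\ge T .
\end{equation}
Let $\sigma$ be the infimum of the times $t$ at which one of the following conditions fails.
\begin{itemize}
\item[(C1)] $t<\sigma_1\wedge\sigma_2$.
\item[(C2)] $|Y_a(t)/Y_a(t_0)-1|\le\eps$ whenever $t_0\in[t-2T,t]$ is a non-negative integer and $a$ is live at $t_0$.
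\item[(C3)] $\sum_{a\text{ not live}}Y_a(t)\le m\log^3n$.
\item[(C4)] The set of times in $[0,t]$ at which some opinion is dying has measure at most $T_*$.
\item[(C5)] If some opinion is dying, then every live opinion $a$ has $Y_a(t)\ge s_*/2$.
\item[(C6)] $|\ip f{(I-K(t))f}-\rho_t\ip f{(I-J)f}|\le\eta\|f\|^2$ for all $f\in{\rm span}\{\one_a(t)\colon a\text{ live}\}$.
\end{itemize}
Note that $0<\sigma\le n^2$. By \eqref{eq:approx}, \eqref{eq:cov} and the bilinear form of (C6), for live $a,b$ and $t<\sigma$,
\begin{equation}\label{eq:covlive}
\frac{\dd}{\dd t}\langle Y_a,Y_b\rangle_t=2\beta\rho_t\Big(Y_a\one\{a=b\}-\frac{Y_aY_b}n\Big)+O(\eta)\sqrt{Y_aY_b},
\end{equation}
with a constant that depends only on $\beta$. The next lemma, proved in Appendix~\ref{appB}, will show that two communities do not become small at the same time.

\begin{lemma}\label{lem:corner}
Let $\psi(x,y)=\sqrt{xy}\,(x+y)^{-3/2}$. If $\eta$ is small enough, then for $a\ne b$ the process $\psi(Y_a,Y_b)$, stopped at $\theta_a\wedge\theta_b\wedge\sigma$, is a supermartingale.
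\end{lemma}

\begin{proposition}\label{prop:boot}
For every sufficiently small $\eta>0$, $\sigma=n^2$ whp.
\end{proposition}

\begin{proof}
We show that whp (C2)--(C6) hold at time $\sigma$, with strict inequality in (C4) and (C6), and that (C1) holds at time $\sigma$ unless $\sigma=n^2$. This suffices: the quantities in (C4) and (C6) are right-continuous, and those in (C2), (C3) and (C5) are right-continuous and piecewise constant.

\medskip\noindent
\emph{Step I: conditions (C2) and (C3).} For (C2), use \eqref{eq:slow} and a union bound over $a$ and $t_0$, noting that $\eps^2\ell\ge\log^{3/2}n$. For (C3), the process $\sum_a[\ell\,\one\{t<\theta_a\}+Y_a(t)\one\{t\ge\theta_a\}]$ is a non-negative supermartingale starting at $m\ell$. It ever exceeds $m\log^3n$ with probability at most $1/\log n$.

\medskip\noindent
\emph{Step II: condition (C4).} Every change of $V_a$ adds at least $\frac14$ to the quadratic variation of $Y_a$. On $\{\theta_a<\sigma\}$ we have $Y_a(\sigma)\le m\log^3n+2$. So the expected number of changes of $V_a$ during $(\theta_a,\sigma]$ is at most
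\[
4\,\E[Y_a(\sigma)^2;\theta_a<\sigma]\le4(m\log^3n+2)\,\ell .
\]
Summed over $a$, the number of such changes is whp at most $m^2\log^6n$.

While $V_a$ does not change, no edge leaving it is created, and before $\sigma$ each such edge is removed at rate at least $\frac12$. Consider a given interval of length $12\log n$. The probability that it ends before $\sigma$, that $V_a$ does not change during it, and that $D_a>0$ at its end, is at most $n^2\cdot n^{-6}$. Take a union bound over $a$ and over integer starting times. It follows that whp the total time spent dying up to $\sigma$ is at most $14(m^2\log^6n+m)\log n<T_*$.

\medskip\noindent
\emph{Step III: condition (C5).} Initially $\psi(Y_a,Y_b)\le n^{-9/20}$. Suppose that $\theta_a\le\theta_b\wedge\sigma$ and $Y_b(\theta_a)\le s_*$. At time $\theta_a$ both $Y_a$ and $Y_b$ then lie in $[\ell-2,s_*]$, so that $\psi\ge1/s_*$. By Lemma~\ref{lem:corner}, the probability that this happens for some pair is at most
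\[
m^2s_*n^{-9/20}\le n^{-1/20}\log^{10}n .
\]
So whp, for each $a$ with $\theta_a\le\sigma$, every opinion $b$ that is live at $\theta_a$ has $Y_b(\theta_a)>s_*$. Since $s_*/T_*=\log^2n$, \eqref{eq:slow} shows that whp all these $Y_b$ stay above $s_*/2$ until $(\theta_a+T_*)\wedge\sigma$. If $a$ is dying at time $\sigma$, then $\sigma\le\theta_a+T_*$ by (C4).

\medskip\noindent
\emph{Step IV: condition (C6).} We apply Proposition~\ref{prop:window} on the windows $[t_0,t_0+2T]$ with $t_0\in T\mathbb N_0$. We take $\zeta=\eta/4$, and let $\cA$ be the set of opinions that are live at $t_0$. None of them retires within the window. So (a) follows from (C2). By (C3), $|B(t)|\le Cm\log^3n$. For the rest of (b), and for (c), there are two cases.
\begin{itemize}
\item Some opinion is dying at $t_0$. By (C5) and (C2), $N_a(t)\ge s_*/4$ for $a\in\cA$ throughout the window, so the first alternative in (c) holds. For $f\in\cS(t)$ we have $\|K^jf\|_\infty\le\|f\|_\infty\le2\|f\|/\sqrt{s_*}$. Hence $\|I_BK^jf\|^2\le4|B|\|f\|^2/s_*\le\eps^2\|f\|^2$.
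\item No opinion is dying at $t_0$. Then $B(t)=R(t)^c$ throughout the window. By \eqref{eq:off} and induction, $\|I_BK^jI_{B^c}\|\le j/n$, which gives (b). During the last $\log n$ time units, a vertex $i\in R(t)$ has held only opinions in $\cA$, and their communities had size at least $\ell/2$. So $K_{ii}\le2/n+2/\ell\le\eps$.
\end{itemize}
For $t_0=0$, condition (d) holds with $b=0$. For $t_0>0$, (C6) gives (d) with $b=1-\rho/2$, since $1-\rho_{t_0}+\eta\le1-\rho/2$.

By a union bound, the conclusion of Proposition~\ref{prop:window} holds whp in all windows. Either $\sigma\le2T$, or $\sigma\in[t_0+T,t_0+2T]$ for some window with $t_0>0$. In the latter case $0\le\rho_{\sigma-t_0}-\rho_\sigma\le\rho_{\sigma-t_0}-\rho$. By \eqref{eq:T}, in both cases (C6) holds at time $\sigma$ with $3\eta/4$ in place of $\eta$.

\medskip\noindent
\emph{Step V: condition (C1).} Call $t<\sigma$ \emph{calm} if $t\ge1$ and no opinion is dying during $[t-1,t]$. By (C4), the times before $\sigma$ that are not calm have measure at most $T_*+m+1\le2L/\log^2n$. By Lemmas~\ref{lem:mimic}--\ref{lem:deg}, it suffices to prove that calm times are $(\rho/30)$-mixing.

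The condition on the mean degree follows from (C3) and $\sum_{i\in[n]}(\delta_i-1)=0$. For the gap, let $t$ be calm. During $[t-1,t]$ the set $R$ is constant and is the union of the live communities. Let $f\perp\one$ be a unit vector supported in $R$, and put $\alpha=\ip f{(I-K(t))f}$. For $s\le t$,
\[
I-K(t)=\ee^{-(t-s)}(I-K(s))+\int_s^t\dd s'\,\ee^{-(t-s')}(I-\Pi(s')),
\]
and all terms are positive semi-definite. Hence there is an $s\in[t-1,t]$ with $\|(I-\Pi(s))f\|^2\le\ee\alpha$. For this $s$ we also have $\ip f{(I-K(s))f}\le\ee\alpha$. The vector $h=\Pi(s)f$ is orthogonal to $\one$ and lies in the span of the live indicators at time $s$. By (C6), and the triangle inequality for the seminorm defined by $I-K(s)$,
\[
\tfrac12\rho(1-\ee\alpha)\le\tfrac12\rho\|h\|^2\le\ip h{(I-K(s))h}\le4\ee\alpha .
\]
So $\alpha\ge\rho/(9\ee)$. By \eqref{eq:approx}, $\ip f{\Gamma(t)f}\ge\rho/30$.
\end{proof}

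From now on we let $\eta=\eta_n\to0$ so slowly that $\sigma=n^2$ whp. By (C3), before $\sigma$ at most $m\log^4n=o(n)$ vertices hold an opinion that is not live. Combining this with (C6) and \eqref{eq:approx}, we get
\begin{equation}\label{eq:arch}
D_S=\rho_tN_S(1-p_S)+o(n),\qquad D=\rho_t\sum_aN_a(1-p_a)+o(n),
\end{equation}
uniformly in $t<\sigma$ and $S\subseteq[m]$. If $S$ contains only live opinions, then the first error is $o(N_S)$.

\subsubsection{Proof of Theorem \ref{thm:fw}}

The processes $y_i(t)=Y_{S_i}(nt\wedge\sigma)/n$ are martingales with jumps at most $2/n$. Whp they are uniformly within $O(\eps)$ of $p_{S_i}(nt)$ for $t\le n$. We have $\rho_{nt}\to\rho$ for $t>0$. So Lemma~\ref{lem:mart} and \eqref{eq:arch}, applied to $S_i$, $S_j$ and $S_i\cup S_j$, give
\[
\langle y_i,y_j\rangle_t=2\beta\rho\int_0^t\dd s\,y_i(s)(\one\{i=j\}-y_j(s))+o(1)
\]
in probability, locally uniformly in $t$. The covariation rates are bounded. Hence the sequence is tight, and every limit point is a continuous solution of the Fisher--Wright martingale problem on the simplex. This problem is well posed \cite[Theorem 8.2.8]{EK}. \qed

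\subsubsection{Proof of Theorem \ref{thm:cons}}

Let $\theta$ be the first time that at most one opinion is live. Before $\sigma$, some opinion is live by (C3). If two opinions are live, then one of them has $p_a\le\frac12$, and $D_a>0$ by \eqref{eq:arch}. By (C4), every dying period that ends before $\sigma$ lasts at most $T_*$. So, on $\{\sigma=n^2\}$,
\begin{equation}\label{eq:tautheta}
\theta\wedge n^2\le\tau\wedge n^2\le\theta+T_*,\qquad T_*=o(n).
\end{equation}
If moreover $\tau<n^2$, then exactly one opinion is live at time $\tau$, and it is held by at least $n-m\log^4n$ vertices. It remains to find the law of $\tau/n$, which will also show that $\tau<n^2$ whp.

\medskip\noindent
\emph{Step I: moments.} Put $y_a(t)=Y_a(nt\wedge\sigma)/n$ and $h_k(t)=\E\sum_ay_a(t)^k$, so that $h_1=1$. Apply Taylor's formula, using \eqref{eq:covlive} for the live opinions and (C3) for the others. For fixed $k\ge2$ this gives
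\[
h_k(t)=\sum_ap_a(0)^k+\beta\rho k(k-1)\int_0^t\dd s\,(h_{k-1}(s)-h_k(s))+o(1),
\]
locally uniformly in $t$. Without the error term, these are the backward equations of the coalescent started from $k$ blocks. Its block count at time $t>0$ converges in total variation to $\cK_t$ as $k\to\infty$. Hence, with $H_n(t)=\E\sum_ap_a(0)^{\cK_t}$,
\begin{equation}\label{eq:mom}
\lim_{k\to\infty}\limsup_{n\to\infty}|h_k(t)-H_n(t)|=0,\qquad t>0 .
\end{equation}

\noindent
\emph{Step II: a small minority does not linger.} Fix $\alpha\in(0,\frac14)$. Suppose that $Y_a\ge(1-\alpha)n$ at some given time before $\sigma$. From that time on, let $X$ be the sum of $Y_b$ over the live opinions $b\ne a$. This is a non-negative supermartingale: it moves as a martingale, apart from downward jumps at the times $\theta_b$. Either $X=0$ or $X>\ell$.

While $0<X\le n/2$, its martingale part has jumps at most $2$, and variance rate at least $cX$ by \eqref{eq:arch}. So $\sqrt X$ has drift at most $-c/\sqrt X\le-c/\sqrt n$. The expected time until $X=0$, or $X>n/2$, or $\sigma$ occurs, is therefore at most $C\sqrt\alpha\,n$. The probability that $X$ ever exceeds $n/2$ is at most $2\alpha$. Thus $\theta\wedge\sigma$ occurs within a further time $\alpha^{1/4}n$, with conditional probability at least $1-C\alpha^{1/4}$.

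\medskip\noindent
\emph{Step III: conclusion.} On $\{\tau\le nt,\sigma=n^2\}$ we have $\max_ay_a(t)=1-o(1)$. Hence
\[
\PP(\tau\le nt)\le h_k(t)+o(1).
\]
Conversely, $\sum_ay_a^k\le(\max_ay_a)^{k-1}$. So Step II and \eqref{eq:tautheta} give
\[
h_k(t)\le\PP\big(\tau\le n(t+2\alpha^{1/4})\big)+C\alpha^{1/4}+(1-\alpha)^{k-1}+o(1).
\]
The functions $H_n$ are equicontinuous on $(0,\infty)$, because the law of $\cK_t$ is continuous in $t$ in total variation. Let $n\to\infty$, then $k\to\infty$, then $\alpha\downarrow0$. With \eqref{eq:mom}, we obtain $\PP(\tau\le nt)-H_n(t)\to0$.

Since $H_n(t)\ge\PP(\cK_t=1)$, the sequence $\tau/n$ is tight, and so $\tau<n^2$ whp. If $\max_ap_a(0)\to0$, then $H_n(t)\to\PP(\cK_t=1)$. This gives the last claim. \qed

\subsubsection{Proof of Theorem \ref{thm:arch}}

For $t<n^2$ the claim is \eqref{eq:arch}. For $t\ge n^2$, Theorem~\ref{thm:cons} shows that whp $D(t)=0$ and $\sum_ap_a(t)^2=1-o(1)$. \qed

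\section{Conclusions}
\label{sec:concl}

We have shown that at large degree the Holme--Newman model has a sharp transition at $\beta=1$, wherever the initial densities lie. The size of the largest final community jumps at the transition, while the density of discordant edges on the arch vanishes linearly. Two features make the exact solution possible: the rewiring keeps the degrees regular, and it relaxes the adjacency matrix towards an orthogonal projection. The following questions remain open.
\begin{itemize}
\item The simulations in \cite{HN} have bounded degree and $m$ proportional to $n$. Our results do not cover bounded degree. For $m$ proportional to $n$ we prove only the polarised phase $\beta<1$, and we do not know whether the threshold is still $1$.
\item At $\beta=1$ we control only bounded times. The width of the critical window, and the final state inside it, are unknown.
\item If only discordant edges are rewired, as in \cite{D12,BS}, then the equations no longer close. The same is true in general for the nonlinear model of \cite{BBHM}. Our theorems do not apply to these models.
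\item We have identified the edge counts between communities along the arch. It would be interesting to identify the full graphon.
\end{itemize}

\appendix

\section{Preliminaries: Freedman's inequality for matrices}
\label{appA}

Let $\mathcal M$ be a compensated sum of jumps with values in the symmetric $d\times d$ matrices, with $\mathcal M(0)=0$. Assume that there are finitely many types of jump, with bounded predictable rates and predictable sizes. Suppose that all jumps have norm at most $b$, and that $\int\dd t\sum{\rm rate}\cdot({\rm jump})^2\preceq vI$. Then, for $x>0$,
\begin{equation}\label{eq:freed}
\PP\Big(\sup_t\|\mathcal M(t)\|\ge x\Big)\le2d\exp\Big(-\frac{x^2}{2v+2bx/3}\Big).
\end{equation}
This is \cite[Theorem 1.2]{Tr}, applied to $\pm\mathcal M$ and carried over to continuous time by discretisation; see also \cite{BGM}.

\section{Proof of some lemmas of Sections \ref{sec:bounded} and \ref{sec:super}}
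\label{appB}

\begin{proof}[Proof of Lemma \ref{lem:deg}]
Let $\lambda=\pm10\eps^{-1}\log n$ and $b=\ee^{|\lambda|\eps/4}$. Then $b^2=n^5$ and $\lambda^2/L\to0$. Put $\varphi_i=\ee^{\lambda(\delta_i-1)}$ and $\Sigma=\sum_{i\in R}\varphi_i$. The shrinking of $R$ only lowers $\Sigma$. Replacing an edge $ij$ in $R$ by $ik$ raises $\Sigma$ by at most
\[
\frac\lambda L(\varphi_k-\varphi_j)+\frac{\lambda^2}{L^2}(\varphi_k+\varphi_j).
\]
We sum this against the rates $\frac L2P_{ij}\Pi_{ik}$, using that $\Pi$ is doubly stochastic. Before $\sigma_1$, the drift of $\Sigma$ is then at most
\[
\frac\lambda2\sum_{i,j\in R}P_{ij}(\varphi_i-\varphi_j)+\frac{2\lambda^2}L\Sigma
=-\frac14\sum_{i,j\in R}W_{ij}\frac{\lambda(\delta_i-\delta_j)(\varphi_i-\varphi_j)}{\delta_i\delta_j}+\frac{2\lambda^2}L\Sigma .
\]
Let $f_i=\sqrt{\varphi_i}$ on $R$, and $f_i=0$ elsewhere. Since $(x-y)(\ee^x-\ee^y)\ge4(\ee^{x/2}-\ee^{y/2})^2$, the drift is at most
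\[
-\ip f{\Gamma f}+2\lambda^2\Sigma/L .
\]

Now consider a $\gamma$-mixing time. Let $\bar f$ be the mean of $f$ over $R$, and put $V=\sum_{i\in R}(f_i-\bar f)^2$. Since $\Gamma\one_R=0$, we have $\ip f{\Gamma f}\ge\gamma V$. The numbers ${\rm sign}(\lambda)(\delta_i-1)$, $i\in R$, are at least $-\eps$ and have mean at most $\eps/4$. So at least one sixth of them are at most $\eps/2$, and for these $f_i\le b$. Hence $V\ge\frac16|R|(\bar f-b)_+^2$, and
\[
\Sigma=V+|R|\bar f^2\le13V+2nb^2 .
\]
At $\gamma$-mixing times the drift of $\Sigma$ is therefore at most $nb^2$.

It follows that $\ee^{-2\lambda^2\kappa(t)/L}\Sigma(t)+nb^2(n^2-t)$, stopped at $\sigma_1$, is a non-negative supermartingale. Its initial value is at most $2n^3b^2$. On the event in the lemma, $2\lambda^2\kappa(\sigma_1)/L\le400\eps^{-2}\le\log n$, and $\Sigma(\sigma_1)\ge b^4$ for one of the two signs of $\lambda$. So this event has probability at most $4n^4/b^2=4/n$.
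\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:corner}]
Direct differentiation, and the inequality $4/(x+y)\le1/x+1/y$, give
\[
x\psi_{xx}+y\psi_{yy}=\psi\Big[\frac3{4(x+y)}-\frac14\Big(\frac1x+\frac1y\Big)\Big]\le-\frac\psi{16}\Big(\frac1x+\frac1y\Big).
\]
Since $\psi$ is homogeneous of degree $-\frac12$, we have $x^2\psi_{xx}+2xy\psi_{xy}+y^2\psi_{yy}=\frac34\psi\ge0$. Also $|\partial_x^i\partial_y^j\psi|\le C\psi x^{-i}y^{-j}$ for $i+j\le3$.

Apply Taylor's formula at $(x,y)=(Y_a,Y_b)$, where $x,y>\ell$. The first-order terms have no drift, by Lemma~\ref{lem:mart}. By \eqref{eq:covlive}, the second-order terms have drift at most $(-\beta\rho/16+C\eta)\,\psi\,(1/x+1/y)$. The jumps are at most $2$, so the remainder has drift at most $(C/\ell)\,\psi\,(1/x+1/y)$. For small $\eta$ and large $n$, the total is negative.
\end{proof}

\end{document}
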